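\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[total={170mm,225mm},top=25mm,left=25mm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fq}{\mathfrak q}
\newcommand{\one}{\mathbf 1}

\title{Realizing the Nottingham group with finite ramification}
\author{Claude}
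\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a finite field of characteristic $p\ge5$. We show that the Nottingham group of $k$ is the Galois group of an extension of $\Q$ which is ramified at only finitely many primes, and that the same holds over every number field. For every prime $\ell\not\equiv0,1\pmod p$ we also realize it as the Galois group of an everywhere unramified geometric cover of a projective curve over $\F_\ell$. Hence the finiteness theorem of de Jong and Gaitsgory for linear representations over $k((t))$ does not extend to actions on $k[[t]]$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the 1930s Scholz and Reichardt proved that every finite $p$-group, for $p$ odd, is a Galois group over $\Q$ (see \cite[\S2.1]{Ser92}). They build the extension one central layer at a time and pay for each layer with a new ramified prime. The same procedure realizes many infinite pro-$p$ groups, as shown by Hajir, Larsen, Maire, and Ramakrishna \cite{HLMR24}, but it introduces infinitely many primes. Whether a given infinite pro-$p$ group occurs with \emph{finite} ramification is a harder question, since a fixed set of primes must then remove infinitely many obstructions.

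For linear groups there is a method of doing this. It was introduced by Ramakrishna \cite{Ram99}, and it was greatly extended by the relative deformation theory of Fakhruddin, Khare, and Patrikis (\cite{FKP21} and \cite{FKP22}). Recent results in this direction are the open image representations of Ray \cite{Ray26} and the lifting theorem of Luo \cite{Luo26}. In all of these works the layers of the target group are copies of a single adjoint representation, so that one Selmer group controls all the obstructions.

Linear groups account for only a part of the problem. Every infinite finitely generated pro-$p$ group has a just infinite quotient, and Boston \cite{Bos99} proposed to study Galois groups with restricted ramification through such quotients. The basic example of a just infinite pro-$p$ group which is neither linear nor a branch group is the \emph{Nottingham group} $\N(k)$ of a finite field $k$ of characteristic $p$. It consists of the $k$-algebra automorphisms $g$ of $k[[t]]$ with $g(t)\equiv t\pmod{t^2}$. It is finitely generated, and yet it contains every countably based pro-$p$ group (see \cite{Cam97} and \cite{Cam00}). This leads to the following question.

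\begin{quest}\label{QuestionQ}
Is $\N(k)$ the Galois group of an extension of $\Q$ which is ramified at only finitely many primes?
\end{quest}

Over suitable number fields with complex places there is a shortcut, because the maximal pro-$p$ extension unramified outside $p$ can have a free Galois group of rank at least $2$. This is the starting point of Greenberg's construction \cite{Gre16}. Over $\Q$ it only yields semi-direct products with a non-trivial group of order prime to $p$ (see also \cite{LM26}). It cannot answer Question \ref{QuestionQ}, as not even $\Z_p^2$ is a Galois group over $\Q$. To our knowledge the question was open for every $k$. We prove the following result.

\begin{theorem}[See Theorems \ref{FiniteRamification} and \ref{AllFields}]\label{TheoremA}
Assume $p\ge5$. Every number field has a Galois extension with group $\N(k)$ which is ramified at only finitely many primes. Over $\Q$ we can arrange that every ramified prime other than $p$ has ramification index $p$.
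\end{theorem}

We follow the two-step plan of \cite{FKP21}. In \S3 we construct representations into arbitrarily large finite quotients of $\N(k)$, using a version of the doubling method of Khare, Larsen, and Ramakrishna \cite{KLR05}. In \S4 we fix the set of primes and continue lifting, allowing ourselves at each step to revise a bounded number of the layers already chosen.

Three difficulties do not arise in the linear case. Firstly, the adjoint representation is the module of vector fields $k((t))\frac{d}{dt}$. The action on it does not commute with multiplication by $t$, so the coefficient module changes from one layer to the next. Secondly, our inertia generators have order $p$. Such an element is not a small deformation of the identity, so each auxiliary prime really ramifies and disturbs the representation at the moment it is added. Thirdly, the resulting local conditions are not balanced in the individual layers.

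For these reasons we do not lower a Selmer group one prime at a time. We add a single large set of primes, chosen so that the linearized lifting problem becomes triangular. The leading terms of its diagonal blocks depend only on the number of the layer modulo $p$, and this lets us invert them for all layers at once. The group-theoretic input is an infinitesimal rigidity property of $\N(k)$ (Lemma \ref{Relators}). It is a counterpart of Klopsch's determination of the automorphisms of $\N(k)$ in \cite{Klo00}. The one quantity which the Chebotarev density theorem does not control is the value of a new cocycle on the Frobenius of its own prime. We neutralize it by adding primes in triples.

The construction also works over function fields, where no wild ramification is needed. Let $X$ be a smooth curve over a finite field of characteristic $\ell\ne p$. De Jong \cite{dJ01} conjectured that every continuous representation $\pi_1(X)\to\GL_n(k((t)))$ has finite image on the geometric fundamental group, and Gaitsgory \cite{Gai07} proved this for odd $p$. B\"ockle \cite{Boc02} formulated an analogous conjecture for even representations of totally real fields. One can ask whether linearity is essential here.

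\begin{quest}\label{QuestiondJ}
Does every continuous action of $\pi_1(X)$ on the $k$-algebra $k[[t]]$ have finite image on the geometric fundamental group?
\end{quest}

We show that the answer is negative, even for projective curves.

\begin{theorem}[See Theorems \ref{AllFields} and \ref{Unramified}]\label{TheoremB}
Assume $p\ge5$, and let $\ell\not\equiv0,1\pmod p$ be a prime. Every global function field of characteristic $\ell$ has a tamely and finitely ramified geometric Galois extension with group $\N(k)$. Moreover, there is a smooth projective geometrically connected curve $X/\F_\ell$ and a continuous homomorphism $\pi_1(X)\to\N(k)$ which is surjective on the geometric fundamental group.
\end{theorem}

The extension of $\Q$ in Theorem \ref{TheoremA} is totally real, so B\"ockle's conjecture has no such non-linear extension either. We do not treat $p=2,3$, nor function fields of characteristic $\ell\equiv1\pmod p$. We also make no claim about tamely ramified extensions of number fields (see Remark \ref{Wild}).

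\section{Notation}

We fix a prime $p\ge5$ and a finite field $k$ of degree $f$ over $\F_p$. Congruences between integers are modulo $p$. We write $[x,y]=xyx^{-1}y^{-1}$ and $\N=\N(k)$.

For $i\ge1$ let $\N_i$ be the open normal subgroup of those $g\in\N$ with $g(t)\equiv t+xt^{i+1}\pmod{t^{i+2}}$ for some $x\in k$. We call $x$ the \emph{coefficient} of $g$ in degree $i$. If $x\neq0$, we say that $g$ has \emph{depth} $i$. Let $W=k((t))\frac d{dt}$, on which $\N$ acts $k$-linearly by conjugation of derivations. For $a\in\Z$ put $e_a=t^{a+1}\frac d{dt}$ and $W_a=k[[t]]e_a$. We write $W_{[a,b)}=W_a/W_b$.

For $g\in\N_i$ the operator $g-1$ on $k((t))$ differs from the derivation $(g(t)-t)\frac d{dt}$ by an operator which raises valuations by at least $2i$. Together with $[e_i,e_j]=(j-i)e_{i+j}$, this gives the following standard facts. If $g\in\N_i$ and $g'\in\N_j$ have coefficients $x$ and $y$, then
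\begin{gather}
[g,g']\in\N_{i+j}\text{ has coefficient }(j-i)xy,\label{comm}\\
(g-1)e_a\equiv(a-i)x\,e_{a+i}\pmod{W_{a+i+1}}.\label{act}
\end{gather}
In particular $\N_{b-a}$ acts trivially on $W_{[a,b)}$. Moreover, $g\mapsto(g(t)-t)\frac d{dt}$ induces an $\N$-equivariant isomorphism
\begin{equation}\label{exp}
\N_a/\N_b\simeq W_{[a,b)}\qquad\text{for }1\le a<b\le2a.
\end{equation}
We treat \eqref{exp} as an identification, and we write this group additively when convenient. If $\rho$ is a homomorphism into $\N/\N_b$ and $h$ is a cocycle valued in $W_{[a,b)}$ for the action through $\rho$, then $h\rho$ is again a homomorphism.

By \eqref{comm} with $i=1$ or $i=2$, every element of $\N_n/\N_{n+1}$ is a commutator when $n\ge3$. Hence a set which generates $\N/\N_3$ generates $\N$ topologically. Put $d=2f$. We fix generators $\gamma_1,\dots,\gamma_d$ of $\N$, of which $f$ have depth $1$ and $f$ have depth $2$, and whose coefficients in each of the two depths form an $\F_p$-basis of $k$. We write $w_j$ for the depth of $\gamma_j$.

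For $m\ge1$ prime to $p$ and $x\in k^\times$, the automorphism $t\mapsto t(1+xt^m)^{-1/m}$ sends $t^{-m}$ to $t^{-m}+x$. It has order $p$, depth $m$, and coefficient $-x/m$. We call its conjugates in $\N$ \emph{standard elements}. By \cite{Klo00} these are all the elements of order $p$, but we will not need this.

Until \S5 we work over a global field $F$ with a set of places $S_0$ of the following kind.

\begin{assump}\label{Base}
One of the following holds:
\begin{itemize}
\item $F=\Q$ and $S_0=\{p\}$.
\item $F$ is an imaginary quadratic field of class number prime to $p$ in which $p$ splits, and $S_0$ consists of one of the two primes above $p$.
\item $F=\F_\ell(x)$ for a prime $\ell\not\equiv0,1$, and $S_0=\emptyset$.
\end{itemize}
\end{assump}

In each case $\mu_p\not\subset F$. We write $\Gamma_F$ for the absolute Galois group, and $\Gamma_v$ for a decomposition group at $v$. A \emph{tame prime} is a finite place $v\nmid p$ with $N(v)\equiv1$. For a tame prime the maximal pro-$p$ quotient $G_v$ of $\Gamma_v$ is generated by a Frobenius lift $\sigma_v$ and a generator $\tau_v$ of inertia, subject to the single relation $\sigma_v\tau_v\sigma_v^{-1}=\tau_v^{N(v)}$. We choose $\Gamma_v$, $\sigma_v$, and $\tau_v$ when $v$ is first introduced, and we keep them afterwards. For a finite set $\Sigma$ of tame primes, $G_\Sigma$ is the Galois group of the maximal pro-$p$ extension of $F$ unramified outside $\Sigma\cup S_0$. All homomorphisms and cocycles on profinite groups are continuous.

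\section{Doubling Method}

In this section we construct representations $\Gamma_F\to\N/\N_n$ for all $n$. At this stage the set of ramified primes grows with $n$. We impose a local condition modeled on the one of Scholz and Reichardt.

\begin{defn}
A \emph{Scholz representation} of level $n$ with ramification set $S$ is a homomorphism $\rho_n:G_S\to\N/\N_n$, for a finite set $S$ of tame primes, such that:
\begin{itemize}
\item For $r\in S$ we have $\rho_n(\sigma_r)=1$, and $\rho_n(\tau_r)$ is the image of a standard element of depth less than $n$.
\item The elements $\rho_n(\tau_r)$ generate $\N/\N_n$.
\end{itemize}
\end{defn}

\subsection{Triples of trivial primes}

Let $K/F$ be a finite Galois $p$-extension with group $\Delta$. Let $\Lambda=\F_p[\Delta]$, with $\Gamma_F$ acting by left multiplication. Following \cite{HR08} and \cite{FKP21}, we call a tame prime \emph{trivial} if it splits completely in $K$. At a trivial prime $v$, a cocycle $h$ valued in a $\Lambda$-module restricts to a homomorphism. Thus $h(\sigma_v)$ and $h(\tau_v)$ depend only on the class of $h$, and these two values identify $H^1(\Gamma_v,\Lambda)$ with $\Lambda^2$.

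\begin{prop}[cf. {\cite{KLR05}} and {\cite[\S1.2]{HLMR24}}]\label{Triples}
Suppose we are given the following:
\begin{itemize}
\item A finite Galois $p$-extension $M/F$ containing $K$, and $g\in\Gal(M/K)$.
\item A finite set of places $P$ containing the places which ramify in $M$ and, in the number field case, those dividing $p\infty$.
\item Classes $z_v\in H^1(\Gamma_v,\Lambda)$ for $v\in P$.
\item Functions $\psi_{ij}:\Lambda\to\Lambda$ for distinct $i,j\in\{1,2,3\}$.
\end{itemize}
Then there are distinct trivial primes $q_1,q_2,q_3\notin P$, classes $h_j\in H^1(\Gamma_F,\Lambda)$, and $\omega\in\Lambda$ such that:
\begin{enumerate}
\item $\sigma_{q_j}$ restricts to $g$ on $M$. The class $h_j$ is unramified outside $P\cup\{q_j\}$, it restricts to $z_v$ at each $v\in P$, and $h_j(\tau_{q_j})=1$.
\item $h_i(\sigma_{q_i})=\omega$ for all $i$, and $h_j(\sigma_{q_i})=\psi_{ij}(\omega)$ for $i\ne j$.
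\end{enumerate}
\end{prop}

\begin{proof}
We may enlarge $P$, taking $z_v=0$ at the new places. So we assume that $P$ is non-empty and that the ring of $P$-integers of $K$ is a principal ideal domain. Let $U$ be its unit group. Put $K'=K(\mu_p)$ and $M'=MK'(U^{1/p})$. The extension $K'/K$ is non-trivial and has degree prime to $p$. Fix a primitive $p$-th root of unity $\zeta$.

By Shapiro's lemma, a class $h\in H^1(\Gamma_F,\Lambda)$ corresponds to a character $\chi:\Gamma_K\to\F_p$. For $x\in\Gamma_K$, the coefficient of $\delta\in\Delta$ in $h(x)$ is $\chi(\tilde\delta^{-1}x\tilde\delta)$, where $\tilde\delta\in\Gamma_F$ lifts $\delta$. In the same way the $z_v$ correspond to characters $\chi_w:K_w^\times\to\F_p$ at the places $w$ of $K$ above $P$.

We first produce many primes satisfying (1). Let $\fQ$ be a prime of $K'$ which is split over $F$ and does not lie above $P$. Let $\fq$ and $q$ be the primes of $K$ and $F$ below it. Define $\log_\fQ:\mathcal O_\fq^\times\to\F_p$ by $\alpha^{(N(q)-1)/p}\equiv\zeta^{\log_\fQ\alpha}\pmod\fQ$. The id\`ele class group of $K$ is
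\[
\Big(\prod_{w\mid P}K_w^\times\times\prod_{w\nmid P}\mathcal O_w^\times\Big)\Big/U .
\]
Consider the character of the product which equals $\chi_w$ above $P$, equals $\log_\fQ$ at $\fq$, and is trivial on the other factors. It defines a character $\chi_\fQ$ of $\Gamma_K$ exactly when $\log_\fQ\alpha=-\sum_{w\mid P}\chi_w(\alpha)$ for all $\alpha\in U$. This condition prescribes the Frobenius of $\fQ$ in $\Gal(K'(U^{1/p})/K')=\Hom(U,\mu_p)$.

The group $\Gal(K'/K)$ acts on $\Hom(U,\mu_p)$ by the non-trivial cyclotomic character, while $\Gal(MK'/K)=\Gal(M/K)\times\Gal(K'/K)$. Hence $K'(U^{1/p})$ and $MK'$ are linearly disjoint over $K'$. So there is $g'\in\Gal(M'/K')$ inducing both the prescribed element and $g$. Let $\mathcal C$ be the set of primes $\fQ$ as above whose Frobenius in $M'/K'$ is conjugate to $g'$. It has positive Dirichlet density. For each $\fQ\in\mathcal C$ we choose a decomposition group above $\fQ$, an element $\sigma_q$ restricting to $g'$, and $\tau_q$ with $\chi_\fQ(\tau_q)=1$. Then $q$ and the class $h_\fQ$ corresponding to $\chi_\fQ$ satisfy (1).

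Next, let $\fQ_1,\dots,\fQ_s\in\mathcal C$ lie above distinct primes $q_1,\dots,q_s$. For $\fQ\in\mathcal C$ above a different prime $q$, put
\[
\operatorname{lk}(\fQ_i,\fQ)=\big(h_{\fQ_i}(\sigma_q),\,h_\fQ(\sigma_{q_i})\big)\in\Lambda^2 .
\]
We claim that $(\operatorname{lk}(\fQ_i,\fQ))_{i\le s}$ is equidistributed in $\Lambda^{2s}$ as $\fQ$ runs through $\mathcal C$. Choose generators $\pi_{i,\delta}$ of the ideals $\delta\fq_i$ in the ring of $P$-integers. The reciprocity law gives
\[
\chi_\fQ(\mathrm{Frob}_{\delta\fq_i})=-\log_\fQ\pi_{i,\delta}-\sum_{w\mid P}\chi_w(\pi_{i,\delta}).
\]
The left-hand side is the coefficient of $\delta^{-1}$ in $h_\fQ(\sigma_{q_i})$, and the last sum does not depend on $\fQ$. Let $K_i$ be generated over $K'$ by the field cut out by $h_{\fQ_i}|_{\Gamma_K}$ and by the $p$-th roots of all the $\pi_{i,\delta}$. Then $\Gal(K_i/K')$ embeds in $\Lambda\times\mu_p^\Delta$, and $\operatorname{lk}(\fQ_i,\fQ)$ is the image of the Frobenius of $\fQ$ under a fixed bijection $\Lambda\times\mu_p^\Delta\to\Lambda^2$.

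The inertia groups above $q_i$ generate a subgroup of $\Lambda\times\mu_p^\Delta$ which surjects onto both factors. It is stable under $\Gal(K'/K)$, which acts on the two factors by different characters. Therefore it is the whole product. The fields $M'$ and $K_j$ for $j\ne i$ are unramified above $q_i$. It follows that
\[
\Gal(M'K_1\cdots K_s/K')=\Gal(M'/K')\times\prod_i(\Lambda\times\mu_p^\Delta),
\]
and the claim follows from the Chebotarev density theorem.

Let $\mathcal D\subseteq\mathcal C$ have positive upper density. Call $\fQ_1\in\mathcal C$ \emph{good} for $\mathcal D$ if $\operatorname{lk}(\fQ_1,\cdot)$ takes every value in $\Lambda^2$ on a subset of $\mathcal D$ of positive upper density. If $s$ elements above distinct primes of $F$ are not good, then by the claim $\mathcal D$ has upper density at most $(1-|\Lambda|^{-2})^s$. Hence all but finitely many elements of $\mathcal C$ are good for $\mathcal D$.

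As $\Lambda$ is finite, there is $\omega$ such that $\mathcal D_1=\{\fQ\in\mathcal C:h_\fQ(\sigma_q)=\omega\}$ has positive upper density. Choose $\fQ_1\in\mathcal D_1$ good for $\mathcal D_1$. For $j=2,3$ let $\mathcal D_j$ consist of those $\fQ\in\mathcal D_1$ with $\operatorname{lk}(\fQ_1,\fQ)=(\psi_{j1}(\omega),\psi_{1j}(\omega))$. Choose $\fQ_2\in\mathcal D_2$ good for $\mathcal D_3$. Finally, choose $\fQ_3\in\mathcal D_3$ with $\operatorname{lk}(\fQ_2,\fQ_3)=(\psi_{32}(\omega),\psi_{23}(\omega))$.
\end{proof}

We have no control over $\omega$. The following matrices will confine its effect to one equation out of three. Consider the column vectors
\[
\one=(1,1,1)^t,\qquad\varepsilon=(1,1,-2)^t,\qquad\varepsilon'=(1,1,-\tfrac12)^t,\qquad\eta=(1,-1,0)^t .
\]
Since $p\ge5$, both $(\one,\varepsilon,\eta)$ and $(\one,\varepsilon',\eta)$ are bases of $\F_p^3$. For $D,\lambda,\omega\in\Lambda$ define
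\begin{equation}\label{Hmatrix}
H(D,\lambda,\omega)=D\,\one\one^t+(\omega-D)\,\varepsilon'\varepsilon^t+\lambda\,(\eta\varepsilon^t-\varepsilon'\eta^t)\in M_3(\Lambda).
\end{equation}
All its diagonal entries are equal to $\omega$, and all its row sums are equal to $3D$.

\subsection{Temporary primes}

\begin{lem}[cf. {\cite[Chapter 11]{Koc02}}]\label{Koch}
For a finite set $\Sigma$ of tame primes we have $\dim H^1(G_\Sigma,\F_p)=|\Sigma|+1$, and the map $H^2(G_\Sigma,\F_p)\to\bigoplus_{v\in\Sigma}H^2(G_v,\F_p)$ is injective.
\end{lem}

\begin{proof}
In each case of Assumption \ref{Base}, class field theory gives an exact sequence
\begin{equation}\label{CFT}
0\longrightarrow\F_p\longrightarrow H^1(\Gamma_F,\F_p)\longrightarrow\bigoplus_{v\notin S_0}H^1(\Gamma_v,\F_p)/H^1_{\mathrm{unr}}(\Gamma_v,\F_p)\longrightarrow0 .
\end{equation}
This proves the first claim. Now consider a central extension of $G_\Sigma$ by $\F_p$ whose class dies at all $v\in\Sigma$. The class dies at $v\in S_0$ because $H^2(\Q_p,\F_p)=0$. It dies at the remaining places because they are unramified or archimedean. Restricting to $F(\mu_p)$ and using the Brauer--Hasse--Noether theorem, we see that it dies in $H^2(\Gamma_F,\F_p)$.

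Hence $\Gamma_F\to G_\Sigma$ lifts to the extension. At a place outside $\Sigma\cup S_0$ the lift differs from an unramified local lift by a character, and only finitely many of these characters are ramified. By \eqref{CFT} a twist of the lift is unramified outside $\Sigma\cup S_0$. This twist splits the extension.
\end{proof}

Let $\rho_n$ be a Scholz representation with ramification set $S$. From now on $K$ is the field cut out by $\rho_n$, so that $\Lambda=\F_p[\N/\N_n]$. For $r\in S$ we fix a standard element $\theta_r$ lifting $\rho_n(\tau_r)$, and we let $\mu_r<n$ be its depth. We first allow ramification at a set of primes $T$ which makes the lifting problem unobstructed. This ramification will be removed afterwards. Primes play a similar temporary role in \cite[\S5]{Luo26}.

\begin{lem}\label{Temporary}
There is a finite set $T$ of trivial primes, of any prescribed size at least $|S|$, such that $G=G_{S\cup T}$ has a minimal generating set consisting of the elements $\sigma_r,\tau_r$ for $r\in S$ and of elements $y_1,\dots,y_l$, where $l=|T|-|S|+1$. Moreover:
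\begin{enumerate}
\item For every finite $\Lambda$-module $V$, restriction and evaluation at the $y_j$ give an isomorphism
\[
Z^1(G,V)\simeq\bigoplus_{r\in S}Z^1(G_r,V)\oplus V^l .
\]
\item For $n<n'\le2n$ there is a lift $\rho':G\to\N/\N_{n'}$ of $\rho_n$ with $\rho'(\sigma_r)=1$ and $\rho'(\tau_r)=\theta_r$ for $r\in S$, and with each $\rho'(y_j)$ equal to any prescribed lift of $\rho_n(y_j)$.
\item If $l\ge d$, we can choose the $y_j$ so that $\rho_n(y_j)$ is the image of $\gamma_j$ for $j\le d$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $r\in S$. We apply part (1) of Proposition \ref{Triples} with $F$ in place of $K$, with $K$ in place of $M$, and with $g=1$. We get a trivial prime and a character $\Gamma_F\to\F_p$ ramified only there, which is non-trivial on $G_r$ and trivial on $G_{r'}$ for the other $r'\in S$. Let $T$ be a set of trivial primes of the given size which contains one such prime for each $r$. Using also \eqref{CFT}, we see that $H^1(G,\F_p)\to\bigoplus_{r\in S}H^1(G_r,\F_p)$ is surjective. So the elements $\sigma_r,\tau_r$ are independent in the Frattini quotient of $G$. By Lemma \ref{Koch} they extend to a minimal generating set as stated. Multiplying each $y_j$ by a word in the $\tau_r$ gives (3).

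Let $\Phi$ be the free pro-$p$ group on these generators, and let $R$ be the kernel of $\Phi\to G$. For $v\in T$ lift $\sigma_v$ and $\tau_v$ to $\Phi$. We claim that the elements $\sigma_v\tau_v\sigma_v^{-1}\tau_v^{-N(v)}$ for $v\in S\cup T$ generate $R$ as a closed normal subgroup. Otherwise they are all killed by a non-zero $\Phi$-invariant character $R\to\F_p$. This character defines a central extension of $G$, which is non-split because the generating set is minimal. Its pull-back to each $G_v$ splits, contradicting Lemma \ref{Koch}.

Consider a homomorphism from $\Phi$ to $V\rtimes(\N/\N_n)$, or to $\N/\N_{n'}$, which lifts $\rho_n$. For $v\in T$ it sends $\sigma_v$ and $\tau_v$ into an elementary abelian $p$-group. As $N(v)\equiv1$, it kills the relation at $v$. So only the relations at $S$ matter, and (1) and (2) follow.
\end{proof}

If $h$ is a cocycle valued in $\Lambda$ and $x$ is an element of a $\Lambda$-module $V$, we write $hx$ for the $V$-valued cocycle $g\mapsto h(g)x$. The next result moves the ramification of $\rho'$ from $T$ to new primes, and it records how these primes interact.

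\begin{prop}\label{Move}
Let $T$, $G$, and $\rho'$ be as in Lemma \ref{Temporary}, and let $m\le n$ satisfy $n'\le2m$. Fix $\lambda\in\Lambda$ and a finite set $\Omega$. For each $i\in\Omega$ fix:
\begin{itemize}
\item A standard element of depth $m$, with image $X_i\in W_{[m,n')}$.
\item An element $g_i\in G$ with $\rho_n(g_i)=1$.
\item Elements $D_i\in\Lambda$ and $A_{vi}\in\Lambda$ for $v\in T$.
\end{itemize}
Assume that $m\ge3$, or that the $X_i$ generate the group $W_{[m,n')}$. Assume also that
\begin{equation}\label{MoveEq}
\rho'(\tau_v)+3\sum_{i\in\Omega}A_{vi}X_i=0\quad(v\in T),\qquad\qquad\rho'(g_i)+3D_iX_i=0\quad(i\in\Omega).
\end{equation}
Then there are disjoint ordered triples $Q_i$ of trivial primes outside $S\cup T$, with union $Q$, and cocycles $h_q\in Z^1(G_{S\cup T\cup Q},\Lambda)$ for $q\in Q$, with the following properties.
\begin{enumerate}
\item For $q\in Q_i$ the cocycle $h_q$ is a coboundary on $G_r$ for all $r\in S$, and $h_q(\tau_v)=A_{vi}$ for all $v\in T$. Also, $h_q(\tau_q)=1$, and $h_q(\tau_{q'})=0$ for the other $q'\in Q$.
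\item If $q$ and $q'$ lie in different triples, then $h_{q'}(\sigma_q)=0$. For each $i$ the matrix $(h_{q'}(\sigma_q))_{q,q'\in Q_i}$ is equal to $H(D_i,\lambda,\omega_i)$ for some $\omega_i\in\Lambda$.
\item For every finite $\Lambda$-module $V$, every $h\in Z^1(G,V)$, and every $q\in Q_i$, we have $h(\sigma_q)=h(g_i)$.
\item The homomorphism $\rho_{n'}=\big(\sum_i\sum_{q\in Q_i}h_qX_i\big)\rho'$ is a Scholz representation of level $n'$ with ramification set $S\cup Q$. It agrees with $\rho_n$ modulo $\N_m$. It sends $\tau_q$ to $X_i$ for $q\in Q_i$, and $\tau_r$ to an $\N_m$-conjugate of $\theta_r$ for $r\in S$.
\end{enumerate}
The set $Q$ can be chosen to avoid any given finite set of places.
\end{prop}

\begin{proof}
We note that $W_{[m,n')}$ is a $\Lambda$-module, since $n'-m\le n$. Let $M_0$ be the composite of the field cut out by $\rho'$ and the maximal elementary abelian $p$-extension of $K$ unramified outside $S\cup T\cup S_0$. This is a finite Galois $p$-extension of $F$, and its Galois group is a quotient of $G$.

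We choose the triples one at a time. When we come to $Q_i$, let $M$ be the composite of $M_0$ and the fields $K_q$ cut out by $h_q|_{\Gamma_K}$ for the primes $q$ already chosen. As $h_q(\tau_q)=1$, the group $\Gal(K_q/K)\simeq\Lambda$ is generated by the inertia groups above $q$. The other fields in the composite are unramified at $q$. Hence there is $g\in\Gal(M/K)$ which acts as $g_i$ on $M_0$ and trivially on each $K_q$.

Let $P$ contain $S$, $T$, the primes already chosen, the places dividing $p\infty$, and the places to be avoided. For $v\in T$ let $z_v$ send $\sigma_v$ to $0$ and $\tau_v$ to $A_{vi}$. At the other places of $P$ let $z_v=0$. We apply Proposition \ref{Triples}, taking the functions $\psi$ to be the off-diagonal entries of $H(D_i,\lambda,\omega)$. Each resulting cocycle defines a homomorphism into the $p$-group $\Lambda\rtimes\Delta$ which is unramified outside $S\cup T\cup Q\cup S_0$, so it factors through $G_{S\cup T\cup Q}$. This gives (1) and (2). Part (3) holds because $h|_{\Gamma_K}$ factors through $\Gal(M_0/K)$.

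It remains to check (4). By (1), the restriction of $\rho_{n'}$ to $G_r$ is $\N_m$-conjugate to that of $\rho'$ for $r\in S$. The first equation in \eqref{MoveEq} says that $\rho_{n'}$ is unramified at $T$. For $q\in Q_i$ we have $\rho_{n'}(\tau_q)=X_i$. The rows of $H(D_i,\lambda,\omega_i)$ sum to $3D_i$, so $\rho_{n'}(\sigma_q)=3D_iX_i+\rho'(g_i)$, which is trivial. Finally, the images of the $\tau_r$ generate $\N/\N_m$. Under either of our assumptions they generate $\N/\N_{n'}$ together with the $X_i$.
\end{proof}

\subsection{Lifting modulo $\N_n$}

\begin{thm}\label{Approx}
For every $n\ge1$ there is a Scholz representation of level $n$. Its ramification set can be chosen to avoid any given finite set of places.
\end{thm}

\begin{proof}
For $n=1$ we take $S=\emptyset$. Given $\rho_n$, we take $T$ and $\rho'$ from Lemma \ref{Temporary} with $n'=n+1$. Let $m=n$ if $p\nmid n$, and let $m=n-1\ge4$ otherwise. Choose $f$ standard elements of depth $m$ whose coefficients form an $\F_p$-basis of $k$, and let $X_1,\dots,X_f$ be their images in $W_{[m,n+1)}$.

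If $m=n$, the $X_i$ generate the group $W_{[n,n+1)}$. If $m=n-1$, then $m-1\not\equiv0$, so \eqref{act} with $i=1$ shows that $\Lambda X_1$ contains $W_{[n,n+1)}$. As $\rho'(\tau_v)\in W_{[n,n+1)}$ for $v\in T$, in both cases we can solve the first equation in \eqref{MoveEq} for the $A_{vi}$. We then apply Proposition \ref{Move} with $g_i=1$ and $D_i=\lambda=0$.
\end{proof}

\section{Relative deformation theory}

\subsection{Local conditions}

Let $\theta$ be a standard element of depth $\mu$, and let $a<b$ be integers with $\mu+(b-a)\le a$. Put $V=W_{[a,b)}=\N_a/\N_b$. For $s\ge a$ let $V_s$ be the image of $W_s$ in $V$. We say that a subgroup $Y\subseteq V$ is \emph{full in degree $s$} if $Y\cap V_s$ surjects onto $V_s/V_{s+1}$.

\begin{defn}
We let $I(\theta)\subseteq V$ be the image of $\N_{a-\mu}$ under $g\mapsto[g,\theta]$. We let $Z(\theta)\subseteq V$ be the image of the centralizer of $\theta$ in $\N_a$.
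\end{defn}

These are the changes that we will allow at inertia and at Frobenius, respectively.

\begin{lem}\label{Local}
\leavevmode
\begin{enumerate}
\item $I(\theta)$ and $Z(\theta)$ are subgroups of $V$, and $(\theta-1)V\subseteq I(\theta)$. They do not change if $\theta$ is conjugated by an element of $\N_{b-a}$.
\item $I(\theta)$ is full in all degrees $s\not\equiv2\mu$, and $Z(\theta)$ is full in all degrees $s\equiv\mu$.
\item Let $\varsigma\in\N_{\mu+b-a}$ commute with $\theta$, and let $(\kappa,\iota)\in Z(\theta)\times I(\theta)$. Then $(\kappa\varsigma,\iota\theta)$ is the reduction modulo $\N_b$ of a commuting pair $(\varsigma',\theta')$, where $\varsigma'\in\N_{\mu+b-a}$ and $\theta'$ is $\N_{b-a}$-conjugate to $\theta$.
\item Let $v$ be a tame prime, and let $G_v$ act on $V$ through $\sigma_v\mapsto1$, $\tau_v\mapsto\theta$. Every element of $Z(\theta)\times I(\theta)$ is equal to $(h(\sigma_v),h(\tau_v))$ for some $h\in Z^1(G_v,V)$. If $h$ is a coboundary, then $(h(\sigma_v),h(\tau_v))\in Z(\theta)\times I(\theta)$.
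\end{enumerate}
\end{lem}

\begin{proof}
We have $[gg',\theta]=g[g',\theta]g^{-1}[g,\theta]$, and $\N_{a-\mu}\subseteq\N_{b-a}$ acts trivially on $V$. So the map defining $I(\theta)$ is a homomorphism. On $\N_a$ it induces $1-\theta$. Conjugating $\theta$ by $g$ replaces the two subgroups by their images under $g$. This proves (1). Part (2) follows from \eqref{comm} for $I(\theta)$, and from Lemma \ref{Centralizer} for $Z(\theta)$.

For (3), lift $\kappa$ to an element $\tilde\kappa\in\N_a$ commuting with $\theta$, and write $\iota=[g,\theta]$ with $g\in\N_{a-\mu}$. Take $\theta'=g\theta g^{-1}$ and $\varsigma'=g\tilde\kappa\varsigma g^{-1}$. As $\tilde\kappa\varsigma\in\N_{\mu+b-a}$, it commutes with $g$ modulo $\N_b$.

By (3) with $\varsigma=1$, and since $N(v)\equiv1$, there is a homomorphism $G_v\to\N/\N_b$ with $\sigma_v\mapsto\kappa$ and $\tau_v\mapsto\iota\theta$. It differs from the given homomorphism by the cocycle required in (4). The claim about coboundaries follows from (1).
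\end{proof}

\subsection{Choosing the last set of primes}\label{Last}

We now use the notions of degree, symbol, weight, and relator from Appendix \ref{Appendix}. Let $\mathcal R$ be the finite family of relators in Lemma \ref{Relators}, and let $w_0$ be the largest of their weights. We put
\[
J=p^2+w_0+p,\qquad c=3J .
\]
We choose an integer $m\equiv1$ with $m\ge p^2+2c+1$, and we put
\[
n=m+p^2,\qquad n_0=n+2c+1\le2m .
\]
Let $\rho_n$ be a Scholz representation of level $n$, with ramification set $S$ and standard elements $\theta_r$ of depths $\mu_r$. Fix an integer $B\ge|S|+d$. We apply Lemma \ref{Temporary} with $|T|=(p-1)B$ and $n'=n_0$. Since $l\ge d$, we can arrange that $\rho'(y_j)$ is the image of $\gamma_j$ for $j\le d$. In particular $\rho'$ is surjective. We also fix a standard element $\theta$ of depth $m$, and an index set $\Omega'$ of size $pB$.

For an integer $\nu\ge n_0$ we consider the $\Lambda$-module
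\[
V=W_{[\nu-c,\,\nu+1)} .
\]
Its last layer $V_\nu$ has trivial action. As $\nu-c\ge n+c+1$, Lemma \ref{Local} applies to $V$ and to each of the elements $\theta_r$ and $\theta$. We write $I=I(\theta)$ and $Z=Z(\theta)$. Thus $I$ is full in the degrees $s\not\equiv2$, and $Z$ is full in the degrees $s\equiv1$. We call $h\in Z^1(G,V)$ \emph{admissible} if $(h(\sigma_r),h(\tau_r))\in Z(\theta_r)\times I(\theta_r)$ for all $r\in S$.

The next two lemmas supply the diagonal blocks of the linearized problem. It is essential that the elements which they produce do not depend on $\nu$.

\begin{lem}\label{BlockA}
There are elements $\lambda$ and $A_{vi}$ of $\F_p[\N]$, for $v\in T$ and $i\in\Omega'$, each of degree at least $p^2$, such that the following hold for all $\nu\ge n_0$ and all $s\ge\nu-2J$.
\begin{enumerate}
\item For every $\xi\in V_s$ there is $x\in I\cap V_{s-J}$ with $\lambda x\equiv\xi\pmod Z$.
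\item For every $(\xi_v)\in V_s^T$ there are $x_i\in I\cap V_{s-J}$ with $\sum_{i\in\Omega'}A_{vi}x_i=\xi_v$ for all $v\in T$.
\end{enumerate}
\end{lem}

\begin{proof}
By successive approximation it suffices to solve the equations modulo $V_{s+1}$. All the elements below exist by Lemma \ref{Symbols}, and their degrees are at most $J$.

Let $\lambda$ have degree $p^2+p-1$ and constant symbol $1$. If $s\equiv1$, then $Z$ is full in degree $s$, and we take $x=0$. Otherwise $s-(p^2+p-1)\not\equiv2$. So $I$ is full in this degree, and we can take $x$ with the required leading term. This proves (1).

For (2), divide $T$ into $B$ blocks of size $p-1$, and $\Omega'$ into $B$ blocks of size $p$. Match these blocks in pairs, and put $A_{vi}=0$ unless $v$ and $i$ lie in matched blocks. Label a pair of matched blocks by $v\in\F_p^\times$ and $i\in\F_p$. Choose $j_i\in[p^2,p^2+p)$ with $j_i\equiv i-2$. Let $A_{vi}$ have degree $j_i$, and let its symbol be the indicator function of the class $2-v$.

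To produce a given term of degree $s$ at $v$, take $i=s+v$. Then $s-j_i\equiv2-v\not\equiv2$, so we can choose $x_i\in I\cap V_{s-j_i}$ with any leading coefficient. This coefficient appears in degree $s$ of $A_{vi}x_i$, while $A_{v'i}x_i\in V_{s+1}$ for $v'\ne v$.
\end{proof}

\begin{lem}\label{BlockB}
There are elements $g_i\in\ker\rho'$, for $i\in\Omega'$, such that the following holds for all $\nu\ge n_0$. For every $(\alpha_i)\in V_\nu^{\Omega'}$ there is an admissible $h\in Z^1(G,V)$, valued in $V_{\nu-J}$, with $h(g_i)\equiv\alpha_i\pmod Z$ for all $i\in\Omega'$.
\end{lem}

\begin{proof}
We first define a finite family $\mathcal U$ of elements $u\in\ker\rho'$, each with a weight $w(u)$. It contains the relators of $\mathcal R$ with their weights, viewed as words in $y_1,\dots,y_d$. By Lemma \ref{Relators} we can choose these in $\ker\rho'$. For each of the remaining generators $x$ of $G$, namely $\sigma_r$, $\tau_r$, and $y_j$ with $j>d$, we choose a word $x^\flat$ in $y_1,\dots,y_d$ with $\rho'(x^\flat)=\rho'(x)$. We include $u_x=x(x^\flat)^{-1}$ in $\mathcal U$ with weight $0$.

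For $s\in\Z/p$ let $\mathcal U_s\subseteq\mathcal U$ consist of:
\begin{itemize}
\item $d-1$ relators $u\in\mathcal R$ whose forms $L_s(u)$ are linearly independent.
\item The elements $u_{y_j}$ with $j>d$.
\item The elements $u_{\sigma_r}$ with $s\equiv\mu_r$, and the elements $u_{\tau_r}$ with $s\not\equiv2\mu_r$.
\end{itemize}

For an integer $s\ge\nu-c$ let $\mathcal E_s$ be the group of admissible cocycles $h$ valued in $V_s$ such that $h(y_j)\in V_{s+w_j}$ for $j\le d$. For $h\in\mathcal E_s$ and $u\in\mathcal U$ we have $h(u)\in V_{s+w(u)}$. Moreover, $h(u_x)=h(x)-h(x^\flat)\equiv h(x)\pmod{V_{s+1}}$. For $u\in\mathcal R$, the leading term of $h(u)$ is obtained by applying $L_s(u)$ to the leading terms of $h(y_1),\dots,h(y_d)$. By Lemma \ref{Temporary}(1) and parts (2) and (4) of Lemma \ref{Local}, it follows that
\begin{equation}\label{Leading}
\mathcal E_s\longrightarrow\bigoplus_{u\in\mathcal U_s}V_{s+w(u)}/V_{s+w(u)+1},\qquad h\longmapsto(h(u))_u
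\end{equation}
is surjective.

We now count. As $l-1=|T|-|S|$, we have
\begin{equation}\label{Count}
\sum_{s\in\Z/p}|\mathcal U_s|=p(l-1)+|S|+(p-1)|S|=p|T|=(p-1)|\Omega'| .
\end{equation}
Also $|\mathcal U_s|\le|T|+|S|\le|\Omega'|$. Thus the $p$ integers $|\Omega'|-|\mathcal U_s|$ are non-negative and have sum $|\Omega'|$. So we can assign a class $s_i\in\Z/p$ to each $i\in\Omega'$ in such a way that for every $s$ there is a bijection
\[
\{i\in\Omega':s_i\ne s\}\longrightarrow\mathcal U_s,\qquad i\longmapsto u(i,s).
\]
Choose $j_i\in[p^2+w_0,J)$ with $s_i+j_i\equiv1$. By Lemma \ref{Symbols} there is $\Theta_{iu}\in\F_p[\N]$ of degree $j_i-w(u)$ whose symbol at the class $s+w(u)$ is $1$ if $s\ne s_i$ and $u=u(i,s)$, and is $0$ otherwise.

Every cocycle $h\in Z^1(G,V)$ restricts to a $G$-equivariant homomorphism on $\ker\rho'$, and $\rho'$ is surjective. Hence there is a product $g_i$ of conjugates of the elements $u$, independent of $\nu$, such that
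\[
h(g_i)=\sum_{u\in\mathcal U}\Theta_{iu}h(u)\qquad\text{for all }h\in Z^1(G,V).
\]
For $h\in\mathcal E_s$ we get $h(g_i)\in V_{s+j_i}$. If $s\not\equiv s_i$ and $s+j_i\le\nu$, the coefficient of $h(g_i)$ in degree $s+j_i$ is the leading coefficient of $h(u(i,s))$. By \eqref{Leading} these coefficients can be prescribed independently. If $s\equiv s_i$, then $Z$ is full in degree $s+j_i$. Therefore, given elements $\alpha_i\in V_{s+j_i}$, there is $h\in\mathcal E_s$ with
\[
h(g_i)\equiv\alpha_i\pmod{Z+V_{s+j_i+1}}\qquad\text{for all }i\in\Omega' .
\]
We conclude by successive approximation, starting from $s=\nu-J$.
\end{proof}

We add one more index in order to satisfy \eqref{MoveEq}, and we put $\Omega=\Omega'\sqcup\{0\}$. For all $i\in\Omega$ we let $X_i=X$ be the image of $\theta$ in $W_{[m,n_0)}$. We put $D_i=0$ for $i\in\Omega'$ and $D_0=\lambda$. Since $\lambda$ and the $A_{vi}$ have degree at least $p^2=n-m$, the elements $\lambda X$ and $A_{vi}X$ lie in $W_{[n,n_0)}$. So does $\rho'(\tau_v)$ for $v\in T$.

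As $\rho'$ is surjective, there is $g_0\in G$ with $\rho'(g_0)=-3\lambda X$, and then $\rho_n(g_0)=1$. By Lemma \ref{Symbols} we have $\Lambda X\supseteq W_{[n,n_0)}$. So there are $A_{v0}\in\Lambda$ with
\[
3A_{v0}X=-\rho'(\tau_v)-3\sum_{i\in\Omega'}A_{vi}X .
\]
Now \eqref{MoveEq} holds. Proposition \ref{Move} gives a set of primes $Q$, cocycles $h_q$, and a Scholz representation $\rho_{n_0}$ with ramification set
\[
\Sigma=S\cup Q .
\]
We put $\theta_q=\theta$ and $\mu_q=m$ for $q\in Q$. No further primes will be added.

\subsection{Annihilating the relative obstruction}

The following result takes the place of the vanishing of the relative dual Selmer group in \cite{FKP21}.

\begin{prop}\label{Surjective}
Let $\nu\ge n_0$, and let $\alpha_v,\beta_v\in V_\nu$ for $v\in\Sigma$. There is $h\in Z^1(G_\Sigma,V)$ such that for all $v\in\Sigma$
\[
h(\sigma_v)\equiv\alpha_v\pmod{Z(\theta_v)},\qquad h(\tau_v)\equiv\beta_v\pmod{I(\theta_v)} .
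\]
\end{prop}

\begin{proof}
We show more generally that, given also $\xi_v\in V_\nu$ for $v\in T$, there is $h\in Z^1(G_{\Sigma\cup T},V)$ which satisfies these congruences and has $h(\tau_v)=\xi_v$ for $v\in T$. When all $\xi_v$ are zero, such an $h$ factors through $G_\Sigma$.

We look for $h$ of the form
\[
h=h_0+\sum_{q\in Q}h_qx_q,\qquad h_0\in Z^1(G,V),\quad x_q\in V .
\]
By Lemma \ref{Temporary}(1) and Proposition \ref{Move}(1), there is a cocycle of this form, valued in $V_\nu$, with any prescribed values at $\sigma_r$ and $\tau_r$ for $r\in S$ and at $\tau_q$ for $q\in Q$. After subtracting it we may assume that $\alpha_r=\beta_r=0$ for $r\in S$, and that $\beta_q=0$ for $q\in Q$. The remaining targets still lie in $V_\nu$.

We now restrict to admissible $h_0$ and to $x_q\in I$. The conditions at $S$ then hold by Lemma \ref{Local}(4), and the conditions at $\tau_q$ hold because $h(\tau_q)=x_q$. For $i\in\Omega$ let $\mathbf x$ be the column vector $(x_q)_{q\in Q_i}$, and put
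\[
x_i=\one^t\mathbf x,\qquad x_i'=\varepsilon^t\mathbf x,\qquad x_i''=\eta^t\mathbf x .
\]
These three elements range independently over $I$. By Proposition \ref{Move} and \eqref{Hmatrix},
\[
(h(\sigma_q))_{q\in Q_i}=\big(h_0(g_i)+D_ix_i\big)\one+\big((\omega_i-D_i)x_i'-\lambda x_i''\big)\varepsilon'+(\lambda x_i')\,\eta .
\]
Write $(\alpha_q)_{q\in Q_i}=\alpha_i\one+\alpha_i'\varepsilon'+\alpha_i''\eta$, with coefficients in $V_\nu$. It remains to solve the system
\begin{align}
\lambda x_i'&\equiv\alpha_i''\pmod Z&&(i\in\Omega),\label{E1}\\
\lambda x_i''&\equiv(\omega_i-D_i)x_i'-\alpha_i'\pmod Z&&(i\in\Omega),\label{E2}\\
h_0(g_i)&\equiv\alpha_i\pmod Z&&(i\in\Omega'),\label{E3}\\
\lambda x_0&\equiv\alpha_0-h_0(g_0)\pmod Z,\label{E4}\\
\sum_{i\in\Omega'}A_{vi}x_i&=\xi_v-h_0(\tau_v)-A_{v0}x_0&&(v\in T).\label{E5}
\end{align}
We solve these in order. By Lemma \ref{BlockA}(1), we can solve \eqref{E1} with $x_i'\in I\cap V_{\nu-J}$, and then \eqref{E2} with $x_i''\in I$. By Lemma \ref{BlockB}, we can solve \eqref{E3} with an admissible $h_0$ valued in $V_{\nu-J}$. By Lemma \ref{BlockA}(1) again, we can solve \eqref{E4} with $x_0\in I\cap V_{\nu-2J}$. The right-hand side of \eqref{E5} now lies in $V_{\nu-2J}$, so Lemma \ref{BlockA}(2) gives the remaining $x_i\in I$.
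\end{proof}

\begin{thm}\label{FiniteRamification}
Let $(F,S_0)$ be as in Assumption \ref{Base}. There is a finite set $\Sigma$ of tame primes, avoiding any given finite set of places, and a homomorphism $\rho:G_\Sigma\to\N$ such that the elements $\rho(\tau_v)$ for $v\in\Sigma$ have order $p$ and generate $\N$ topologically.
\end{thm}

\begin{proof}
Let $\Sigma$ be as in \S\ref{Last}. By Theorem \ref{Approx} and Proposition \ref{Move}, we can make it avoid the given set. For $\nu\ge n_0$ we construct homomorphisms $\rho_\nu:G_\Sigma\to\N/\N_\nu$ such that:
\begin{itemize}
\item $\rho_\nu\equiv\rho_n\pmod{\N_m}$.
\item For $v\in\Sigma$, the pair $(\rho_\nu(\sigma_v),\rho_\nu(\tau_v))$ is the reduction of a commuting pair $(\varsigma_v,\theta_v')$, where $\varsigma_v\in\N_{\mu_v+c+1}$ and $\theta_v'$ is $\N_{c+1}$-conjugate to $\theta_v$.
\end{itemize}
By Proposition \ref{Move}(4), the representation $\rho_{n_0}$ has these properties with $\varsigma_v=1$.

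Suppose $\rho_\nu$ is given. The pairs $(\varsigma_v,\theta_v')$ define local lifts, and $\N_\nu/\N_{\nu+1}\simeq\F_p^f$ is central. So by Lemma \ref{Koch} there is a lift $\tilde\rho:G_\Sigma\to\N/\N_{\nu+1}$ of $\rho_\nu$. Modulo $\N_{\nu+1}$ we can write $\varsigma_v=\alpha_v\tilde\rho(\sigma_v)$ and $\theta_v'=\beta_v\tilde\rho(\tau_v)$, with $\alpha_v,\beta_v\in V_\nu$. Let $h$ be the cocycle given by Proposition \ref{Surjective}. The actions on $V$ through $\tilde\rho$ and through $\rho_n$ coincide, because $\N_m$ acts trivially on $V$. Hence $\rho_{\nu+1}=h\tilde\rho$ is a homomorphism.

By Lemma \ref{Local}(1) we have $Z(\theta_v')=Z(\theta_v)$ and $I(\theta_v')=I(\theta_v)$. So $\rho_{\nu+1}$ sends $(\sigma_v,\tau_v)$ to $(\kappa_v\varsigma_v,\iota_v\theta_v')$ for some $\kappa_v\in Z(\theta_v')$ and $\iota_v\in I(\theta_v')$. By Lemma \ref{Local}(3) it has the second property. It has the first one because
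\[
\rho_{\nu+1}\equiv\rho_\nu\pmod{\N_{\nu-c}}
\]
and $\nu-c\ge m$.

This congruence also shows that the reductions of the $\rho_\nu$ modulo any fixed $\N_j$ are eventually constant. They define a homomorphism $\rho:G_\Sigma\to\N$. Each $\rho(\tau_v)$ is a limit of elements of order $p$ and depth $\mu_v$, so it has order $p$. These elements generate $\N/\N_3$, and hence $\N$.
\end{proof}

\begin{rem}\label{Wild}
The count \eqref{Count} leaves no slack. It uses the extra generator in Lemma \ref{Koch}, which comes from the prime in $S_0$ or from the constant field extension. So the argument does not give an extension of $\Q$ unramified at $p$. In the second case of Assumption \ref{Base}, it does give an extension which is unramified at one of the two primes above $p$.
\end{rem}

\section{Main Results}

\begin{thm}\label{AllFields}
Assume $p\ge5$. Let $E$ be a number field, or a global function field of characteristic $\ell\not\equiv0,1\pmod p$. Then $E$ has a Galois extension with group $\N(k)$ which is ramified at only finitely many places. In the function field case the extension is tamely ramified and has the same constant field as $E$.
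\end{thm}

\begin{proof}
Write $E$ as a finite separable extension of $F=\Q$ or $F=\F_\ell(x)$. Let $E'$ be its Galois closure over $F$. In the function field case we also adjoin $\overline\F_\ell$ to $E'$. Apply Theorem \ref{FiniteRamification} with $\Sigma$ avoiding the finitely many places which ramify in $E'$. Let $L$ be the field cut out by $\rho$.

The extension $(L\cap E')/F$ is unramified at $\Sigma$. The inertia groups at $\Sigma$ generate $\Gal(L/F)$, so $L\cap E'=F$. Therefore $\Gal(LE/E)\simeq\Gal(LE'/E')\simeq\N$, and $LE/E$ is the required extension. In characteristic $\ell$ it is tame because $\N$ is a pro-$p$ group.
\end{proof}

As the inertia groups at $\Sigma$ are finite, we can remove them by a base change.

\begin{thm}\label{Unramified}
Assume $p\ge5$.
\begin{enumerate}
\item There is a cyclic field of degree $p$ over $\Q$ which has a totally real Galois extension with group $\N(k)$, unramified outside $p$.
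\item For every prime $\ell\not\equiv0,1\pmod p$ there is a smooth projective geometrically connected curve $X/\F_\ell$ and a homomorphism $\pi_1(X)\to\N(k)$ whose restriction to $\pi_1(X_{\overline\F_\ell})$ is surjective.
\end{enumerate}
\end{thm}

\begin{proof}
Let $F=\Q$ or $F=\F_\ell(x)$. Let $\rho$ and $\Sigma$ be as in Theorem \ref{FiniteRamification}, and let $L$ be the field cut out by $\rho$. Choose a tame prime $v'\notin\Sigma$. By \eqref{CFT} there is a character $\chi:\Gamma_F\to\F_p$ which is ramified at every prime of $\Sigma\cup\{v'\}$. Let $F'$ be the field it cuts out. As $F'$ is ramified at $v'$ and $L$ is not, we have $\Gal(LF'/F')\simeq\N$.

For $v\in\Sigma$ the inertia group in $\Gal(LF'/F)=\N\times\F_p$ is generated by $(\rho(\tau_v),\chi(\tau_v))$. It has order $p$ and meets $\N\times\{0\}$ trivially. So $LF'/F'$ is unramified outside $S_0$. For $F=\Q$ this proves (1), since a pro-$p$ extension of $\Q$ is totally real.

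Let $F=\F_\ell(x)$, and let $X$ be the smooth projective curve with function field $F'$. It is geometrically connected, because $F'/F$ is ramified and has prime degree. The extension $LF'/F'$ is everywhere unramified, so $\rho$ induces a homomorphism $\pi_1(X)\to\N$. The group $\N$ is generated by inertia, so $\Gal(L\overline\F_\ell/F\overline\F_\ell)=\N$. The field $L\overline\F_\ell$ is unramified at $v'$, so it does not contain $F'$. Hence $\Gal(LF'\overline\F_\ell/F'\overline\F_\ell)=\N$, which proves (2).
\end{proof}

\appendix

\section{Lemmas}\label{Appendix}

We collect here the facts about $\N$ that were used above.

\begin{lem}\label{Centralizer}
Let $\theta$ be a standard element of depth $\mu$. Let $s\ge\mu$ satisfy $s\equiv\mu$, and let $y\in k$. Then $\theta$ commutes with an element of $\N_s$ whose coefficient in degree $s$ is $y$.
\end{lem}

\begin{proof}
Conjugation preserves coefficients, so we may assume that $\theta(u)=u+x$, where $u=t^{-\mu}$ and $x\in k^\times$. As $p\nmid\mu$, the map $g\mapsto g(u)$ is a bijection from $\N$ to $u(1+tk[[t]])$. The element $z=\prod_{i=0}^{p-1}\theta^i(t)=t^p+\cdots$ is fixed by $\theta$. Define $g\in\N$ by $g(u)=u-\mu yz^{(s-\mu)/p}$. Then $g\in\N_s$ has coefficient $y$. The automorphisms $g\theta$ and $\theta g$ agree on $u$, so they are equal.
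\end{proof}

We say that $\lambda\in\F_p[\N]$ has \emph{degree} $j$ and \emph{symbol} $\phi:\Z/p\to k$ if
\[
\lambda e_a\equiv\phi(a)e_{a+j}\pmod{W_{a+j+1}}\qquad\text{for all }a\in\Z .
\]
We allow $\phi=0$. As the action is $k$-linear and continuous, we then have $\lambda W_a\subseteq W_{a+j}$.

\begin{lem}\label{Symbols}
For $j\ge p^2$, every function $\phi:\Z/p\to k$ is the symbol of an element of degree $j$. Consequently, if $X\in W_m\setminus W_{m+1}$, then $W_{m+p^2}\subseteq\F_p[\N]X+W_b$ for every $b$.
\end{lem}

\begin{proof}
By additivity we may assume that $\phi$ is non-zero at exactly one class $a_0$. Let $g_r$ have depth $i_r$ and coefficient $x_r$. By \eqref{act} the product $(g_s-1)\cdots(g_1-1)$ has degree $i_1+\dots+i_s$ and symbol
\[
a\longmapsto\prod_{r=1}^sx_r\,(a+i_1+\dots+i_{r-1}-i_r).
\]
Choose $i_1,\dots,i_{p-1}\in[1,p]$ successively so that the first $p-1$ factors vanish at the $p-1$ classes other than $a_0$. Let $j'\le p(p-1)$ be their sum. Put $a'=a_0+j'$ and $i=j-j'\ge p$.

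If $i\not\equiv a'$, we add one factor of depth $i$, which does not vanish at $a_0$. If $i\equiv a'$, we choose $i'\in\{1,2\}$ with $i'\not\equiv a'$, and we add two factors of depths $i'$ and $i-i'$. At $a_0$ they contribute a non-zero multiple of $(a'-i')\cdot2i'$. In both cases we obtain an element of degree $j$ whose symbol is non-zero exactly at $a_0$. We adjust its value by varying $x_1$. The last claim follows by successive approximation.
\end{proof}

Let $\Phi_0$ be the abstract free group on $y_1,\dots,y_d$. It acts on $W$ through the homomorphism $\pi:\Phi_0\to\N$ with $\pi(y_j)=\gamma_j$. A cocycle $h:\Phi_0\to W$ has \emph{order at least $s$} if $h(y_j)\in W_{s+w_j}$ for all $j$. In that case we write $\bar h\in k^d$ for the vector of the coefficients of $e_{s+w_j}$ in $h(y_j)$. Every vector in $k^d$ arises in this way.

We say that $x\in\Phi_0$ has \emph{weight} $i\ge1$ if $\pi(x)\in\N_i$ and there are $k$-linear forms $L_s(x)$ on $k^d$, depending only on $s$ modulo $p$, such that
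\[
h(x)\equiv L_s(x)(\bar h)\,e_{s+i}\pmod{W_{s+i+1}}
\]
for all $s$ and all cocycles $h$ of order at least $s$. A word always comes with a specified weight, to which its forms refer. A \emph{relator} of weight $i$ is a word of weight $i$ with $\pi(x)\in\N_{i+1}$.

\begin{lem}\label{Relators}
There is a finite family $\mathcal R$ of relators such that, for every $s\in\Z/p$, the forms $L_s(x)$ for $x\in\mathcal R$ span a space of dimension at least $d-1$. For any $n'$ we can replace the members of $\mathcal R$ by words in $\pi^{-1}(\N_{n'})$ without changing their weights or their forms.
\end{lem}

\begin{proof}
The generator $y_j$ has weight $w_j$. The words of weight $i$ form a subgroup, on which both $L_s(x)$ and the coefficient of $\pi(x)$ in degree $i$ are additive. A word of weight greater than $i$ also has weight $i$, with zero forms.

Let $x$ and $x'$ have weights $i$ and $j$, and let their images have coefficients $\alpha$ and $\beta$ in these degrees. We have
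\[
h([x,x'])=(1-xx'x^{-1})h(x)+(x-[x,x'])h(x').
\]
By \eqref{comm} and \eqref{act}, the word $[x,x']$ has weight $i+j$ and coefficient $(j-i)\alpha\beta$, and
\begin{equation}\label{Lcomm}
L_s([x,x'])=(j-i-s)\beta L_s(x)+(j-i+s)\alpha L_s(x').
\end{equation}
By induction on $i$, every element of $k$ is the coefficient of a word of weight $i$. Multiplying a relator of weight $i$ by suitable words of weights $i+1,\dots,n'-1$ proves the last claim of the lemma.

There are only $p$ classes $s$, and $k^d$ has finite dimension. So for the first claim it suffices to show that the common kernel of the forms $L_s(x)$, over all relators $x$, has dimension at most $1$. Let $\bar h$ lie in this kernel. For a word $x$ of weight $i$ and coefficient $\alpha$, the value $L_s(x)(\bar h)$ then depends only on $i$ and $\alpha$. We denote it by $D_i(\alpha)$. The maps $D_i:k\to k$ are additive, and $D_1$ and $D_2$ determine $\bar h$. By \eqref{Lcomm},
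\begin{equation}\label{Derivation}
(j-i)D_{i+j}(\alpha\beta)=(j-i-s)\beta D_i(\alpha)+(j-i+s)\alpha D_j(\beta)
\end{equation}
for all $i,j\ge1$ and $\alpha,\beta\in k$. Put $\delta_i=D_i(1)$, which depends $k$-linearly on $\bar h$.

Suppose $s\not\equiv0$. For $i\equiv j$, equation \eqref{Derivation} gives $\beta D_i(\alpha)=\alpha D_j(\beta)$. Hence $D_i(\alpha)=\delta_i\alpha$, and $\delta_i$ depends only on $i$ modulo $p$. Taking $i=p$ and $\alpha=\beta=1$ in \eqref{Derivation} gives $s\delta_j=(s-j)\delta_p$. So $\bar h$ is determined by $\delta_p$.

Suppose $s\equiv0$. Then $D_{i+j}(\alpha\beta)=\beta D_i(\alpha)+\alpha D_j(\beta)$ whenever $i\not\equiv j$. Put $D_i'(\alpha)=D_i(\alpha)-\delta_i\alpha$. The case $(i,j)=(1,2)$ gives $D_3'(\alpha\beta)=\beta D_1'(\alpha)+\alpha D_2'(\beta)$. Setting $\alpha=1$ or $\beta=1$ shows that $D_1'=D_2'=D_3'$. This map is therefore a derivation of the finite field $k$, so it is zero. Since $p\ge5$, we can use the pairs $(1,2)$, $(1,3)$, $(1,4)$, and $(2,3)$. They give
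\[
3\delta_1+\delta_2=\delta_5=\delta_1+2\delta_2 .
\]
Thus $\delta_2=2\delta_1$, and $\bar h$ is determined by $\delta_1$.
\end{proof}

\end{document}
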